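\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{Definition}{Definition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Example}{Example}
\newtheorem{Remark}{Remark}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\EXP}{\mathsf{EXP}}
\newcommand{\poly}{\mathrm{poly}}
\allowdisplaybreaks

\begin{document}
\title{No-Signalling Proofs with Any Constant Number of Provers Characterize PSPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A team of provers is called \textit{no-signalling} if the answers of each subset of the team reveal nothing about the questions sent to the rest. One-round proof systems that are sound against such provers recognize exactly $\PSPACE$ with two provers, and exactly $\EXP$ with polynomially many. In between, membership in $\PSPACE$ has been known only for systems with very small error, and parallel repetition cannot in general reduce the error. The power of three provers with completeness $2/3$ and soundness $1/3$ has therefore been open. In this paper, we prove that every constant number $k\ge2$ of provers yields exactly $\PSPACE$, even with an inverse-polynomial gap and any constant number of rounds. We also prove that two provers yield $\PSPACE$ with polynomially many rounds, and that $n^{o(1)}$ provers cannot yield $\EXP$ in one round unless $\EXP$ has subexponential-space algorithms. The proofs treat the provers as a network with zero-delay nodes, in which a question may depend on answers obtained in the same round. This leads to an exact formula for the no-signalling value of a game, and the ordered factorization of such a network allows the formula to be evaluated in small space.
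\end{abstract}

\section{Introduction}
This paper studies proof systems in which a polynomial-time verifier questions $k$ provers about an input of length $n$. The provers may use any correlation that does not let them signal to one another. Their largest acceptance probability, the \textit{no-signalling value}, is the optimum of a linear program of exponential size, so every language with such a proof system lies in $\EXP$.

For one round, the two ends of the range of $k$ are understood. Ito, Kobayashi and Matsumoto \cite{IKM} showed that every language in $\PSPACE$ has a two-prover system with perfect completeness and exponentially small soundness, and Ito \cite{Ito} showed that two provers recognize nothing more. Kalai, Raz and Rothblum \cite{KRR} showed that polynomially many provers recognize all of $\EXP$.

The closest work on the remaining range is by Holden and Kalai \cite{HK}. They proved that, for a suitable constant $C$, a one-round system with completeness at least $1-2^{-Ck^2}$ and soundness at most $2^{-Ck^2}$ can be decided in space $\poly(n,2^{k^2})$. This gives $\PSPACE$ for $k=O(\sqrt{\log n})$ when the error is negligible. The assumption on the error is a real restriction, because Holmgren and Yang \cite{HY} showed that parallel repetition need not reduce the no-signalling value of a three-prover game. To our knowledge, no upper bound better than $\EXP$ has been proved for three provers with completeness $2/3$ and soundness $1/3$. We are thus led to seek an approximation of the no-signalling value itself.

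\subsection{Main Contribution}
We show that, for every fixed number of provers and rounds, the no-signalling value can be approximated within any inverse polynomial in polynomial space. This determines the power of no-signalling proofs for every constant $k$. We also treat two provers with polynomially many rounds. For negligible soundness, we extend the range $k=O(\sqrt{\log n})$ of \cite{HK} to $k=O(\log n/\log\log n)$ and remove the need for nearly perfect completeness.

Our setting resembles the model of Fong and Yeung \cite{FY} for networks with zero-delay nodes. They split one time slot into ordered stages, so that an input may depend on outputs of the same slot without causing a deadlock. The distributions in their cut-set bound are accordingly products of input kernels and channel kernels, taken in that order. We regard each prover as one stage, let the order be chosen adaptively, and use this ordering twice.
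\begin{enumerate}
\item A nonnegative table is close to a no-signalling strategy if its total mass is close to $1$ under every deadlock-free schedule. The loss does not depend on the alphabets, which are exponentially large in a proof system.
\item The ordered factorization splits any distribution on transcripts into a strategy and a schedule. We use these two factors as a primal and a dual solution, and build the algorithm from them.
\end{enumerate}

Several other ingredients have earlier sources. Relaxing the no-signalling equalities to inequalities is due to Ito \cite{Ito} and to Lancien and Winter \cite{LW}. Converting a relaxed strategy into an exact one, at a loss depending only on $k$, is the approach of \cite{HK}. Ordered factorizations appear in the theory of directed information \cite{Massey}. Writing a distribution as a product of points of two antiblocking sets is the entropy splitting of Csisz\'ar \textit{et al.}\ \cite{CKLMS}. The use of multiplicative weights to solve positive linear programs in few iterations goes back to \cite{LN,Young}.

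\subsection{Paper Outline}
Section~\ref{secNotation} fixes the notation, and Section~\ref{secExamples} gives two examples that locate the difficulty. Section~\ref{secModel} defines games and schedules. Section~\ref{secResults} states the main results. Section~\ref{secFormula} proves the formula for the no-signalling value, and Section~\ref{secTwo} treats two provers. Section~\ref{secAlgorithm} develops the algorithm, and Section~\ref{secSpace} derives the space bounds. Section~\ref{secConclusion} concludes with the cases that remain open. Finite precision is handled in the appendix.

\section{Notation}\label{secNotation}
We write $[k]=\{1,\ldots,k\}$, and $\mathbb{R}_+$ for the nonnegative reals. Inequalities between vectors hold coordinatewise, and $\langle p,z\rangle=\sum_j p_jz_j$. For a finite set $J$ and a set $\cP\subseteq\mathbb{R}_+^J$, we let
\[
\cP^\circ\triangleq\{z\in\mathbb{R}_+^J:\langle p,z\rangle\le1\text{ for all }p\in\cP\}.
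\]
For a probability vector $\nu$ and positive vectors $p$ and $z$ on $J$, we let
\[
\Delta(\nu;p,z)\triangleq\sum_{j\in J}\nu_j\ln\frac{\nu_j}{p_jz_j},
\]
where $0\ln0=0$. Space always means the work space of a deterministic machine.

\section{Two Motivating Examples}\label{secExamples}
The first example shows that, with three provers, questions which are never asked affect the value.

\begin{Example}\label{exAnti}
In the anti-correlation game (see \cite{LW,HY}), the question triple is uniform on $\{110,101,011\}$, and the two provers who receive $1$ must answer with different bits. A no-signalling strategy must also answer the triple $111$, on which at most two of the three pairs of answers differ. The distribution of each pair does not depend on the third question, so the value is at most $2/3$. On the three triples that are asked, however, uniformly random winning answers show no signalling at all.
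\end{Example}

One might respond by testing every question tuple and then repairing the small errors that remain. The second example shows that an error which is small on every fixed tuple need not be covered by a small multiple of any strategy.

\begin{Example}\label{exPointer}
Let two provers have questions and answers in $[M]$. Let $p(a_1,a_2|x_1,x_2)$ equal $1/M$ if $a_1=x_2$ and $a_2=1$, and $0$ otherwise. The mass of $p$ on each question pair is $1/M$. Suppose that $p\le\tau Q$ for a no-signalling strategy $Q$. Then $\tau Q(a_1|x_1)\ge1/M$ for every $a_1$, and hence $\tau\ge1$. A zero-delay node detects this: it questions prover~1, and in the same round forwards the answer to prover~2 as the question $x_2=a_1$. The outcomes it can reach have total mass $1$ under $p$.
\end{Example}

\section{No-Signalling Games and Zero-Delay Schedules}\label{secModel}
Fix $k\ge2$ provers, $r\ge1$ rounds, a finite question alphabet $\cX$ and a finite answer alphabet $\cA$. Let
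\[
D\triangleq kr .
\]

\begin{Definition}
A \textit{position} is a tuple $v=(v_1,\ldots,v_k)$, where $v_i$ is a sequence of at most $r$ pairs from $\cX\times\cA$. The total number of pairs is denoted by $|v|$, and the empty position by $\emptyset$. Prover $i$ is \textit{active} at $v$ if $v_i$ has fewer than $r$ pairs. A \textit{move} at $v$ is a pair $e=(i,x)$ with $i$ active and $x\in\cX$. Appending $(x,a)$ to $v_i$ gives the position $v+(e,a)$. Positions with $|v|=D$ are called \textit{outcomes}, and $\Omega$ is the set of outcomes.
\end{Definition}

\begin{Definition}\label{defNS}
A real function $f$ on positions is \textit{harmonic} if
\begin{equation}
\sum_{a\in\cA}f(v+(e,a))=f(v)\label{eqHarmonic}
\end{equation}
for every position $v$ and every move $e$ at $v$. It is \textit{superharmonic} if \eqref{eqHarmonic} always holds with $\le$, and \textit{subharmonic} if it always holds with $\ge$. A \textit{no-signalling strategy} is a nonnegative harmonic function $Q$ with $Q(\emptyset)=1$.
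\end{Definition}

Here $Q(v)$ is the probability of the answers in $v$ given the questions in $v$. For $r=1$, this is the usual definition. For $r>1$, it is the time-ordered no-signalling condition \cite{SW}: initial segments of the answer sequences depend only on the corresponding initial segments of the question sequences.

\begin{Definition}\label{defGame}
A \textit{game} is a function $G:\Omega\to[0,1]$ such that $\langle G,Q\rangle\triangleq\sum_{v\in\Omega}G(v)Q(v)\le1$ for every no-signalling strategy $Q$. It has \textit{size parameter} $b\in\mathbb{N}$ if $(2k|\cX||\cA|)^D\le2^b$ and every $G(v)$ is a multiple of $2^{-b}$.
\end{Definition}

Consider a verifier with private coins who sends one question to each prover in each round. Let $G(v)$ be the probability that the verifier, when supplied with the answers in $v$, asks the questions in $v$ and accepts. Then $\langle G,Q\rangle$ is the acceptance probability of $Q$, so $G$ is a game.

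We now let questions be asked one at a time. A question may wait for any answer already produced, including an answer of the same round. This is the zero-delay ordering of \cite{FY}, except that the order is not fixed in advance.

\begin{Definition}
A \textit{history} is a sequence $h=(e_1,a_1,\ldots,e_t,a_t)$ of successive moves and answers starting from $\emptyset$. It leads to a position $v(h)$, and it is \textit{complete} if $t=D$. A \textit{schedule} assigns a move at $v(h)$ to each incomplete history $h$. For $p\in\mathbb{R}_+^\Omega$, the \textit{mass} of $p$ under a schedule is the sum of $p(v(h))$ over the complete histories $h$ that follow the schedule.
\end{Definition}

For $p\in\mathbb{R}_+^\Omega$, let $U_p=L_p=p$ on $\Omega$. On the other positions, define recursively
\begin{align}
U_p(v)&\triangleq\max_{e}\sum_{a\in\cA}U_p(v+(e,a)),\label{eqU}\\
L_p(v)&\triangleq\min_{e}\sum_{a\in\cA}L_p(v+(e,a)),\label{eqL}
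\end{align}
where $e$ ranges over the moves at $v$. By backward induction, $U_p(\emptyset)$ and $L_p(\emptyset)$ are the largest and the smallest mass of $p$ under a schedule, and $0\le L_p\le U_p$. The function $U_p$ is superharmonic and $L_p$ is subharmonic. Both are nondecreasing in $p$. We let
\[
\cU\triangleq\{p\in\mathbb{R}_+^\Omega:U_p(\emptyset)\le1\}.
\]

\section{No-Signalling Value, Schedule Value and Their Space Complexity}\label{secResults}
\begin{Definition}
The \textit{no-signalling value} and the \textit{schedule value} of a game $G$ are
\[
\omega(G)\triangleq\max_Q\,\langle G,Q\rangle
\qquad\text{and}\qquad
\omega^*(G)\triangleq\max_{p\in\cU}\,\langle G,p\rangle,
\]
where $Q$ ranges over the no-signalling strategies.
\end{Definition}

\begin{Definition}
Let $k,r,c,s$ be polynomial-time computable functions of the input length $n$, with $kr\le\poly(n)$ and $0\le s<c\le1$. A language has a \textit{$(k,r,c,s)$ no-signalling proof system} if there is a polynomial-time verifier with $k$ provers and $r$ rounds whose game $G$ satisfies $\omega(G)\ge c$ on inputs in the language and $\omega(G)\le s$ on all other inputs.
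\end{Definition}

Our main result is the first theorem below. It is deduced from the three that follow it.

\begin{Theorem}\label{thmMain}
A language with a $(k,r,c,s)$ no-signalling proof system is in $\PSPACE$ in each of the following cases:
\begin{enumerate}
\item[(i)] $k$ and $r$ are constants and $c-s\ge1/\poly(n)$.
\item[(ii)] $k=2$ and $c\ge(1+1/\poly(n))s$.
\item[(iii)] $c\ge2(2k)^{kr}s$.
\end{enumerate}
For arbitrary $k$ and $r$ with $c-s\ge1/\poly(n)$, the language is decidable in space $(nk^{kr})^{O(kr)}$.
\end{Theorem}

\begin{Theorem}\label{thmFormula}
Let $K\triangleq3\cdot2^k(2k)^D$. Every game satisfies
\begin{equation}
\omega(G)+K=\max_{p\in\cU}\,\bigl\{\langle G,p\rangle+K L_p(\emptyset)\bigr\}\label{eqFormula}
\end{equation}
and
\begin{equation}
\omega(G)\le\omega^*(G)\le(2k)^D\omega(G).\label{eqSandwich}
\end{equation}
\end{Theorem}

\begin{Theorem}\label{thmTwo}
If $k=2$, then $\omega(G)=\omega^*(G)$ for every number of rounds.
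\end{Theorem}

\begin{Theorem}\label{thmSpace}
Let $0<\epsilon<1$. Given oracle access to a game $G$ with size parameter $b$, one can compute
\begin{enumerate}
\item[(i)] $\omega(G)$ within additive error $\epsilon$ in space $(bk^D/\epsilon)^{O(D)}$, and
\item[(ii)] $\omega^*(G)$ within a factor $1+\epsilon$ in space $(b/\epsilon)^{O(1)}$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
A verifier can ignore additional provers and rounds. Hence Theorem~\ref{thmMain}(i) and the two-prover system of \cite{IKM} show that, for all constants $k\ge2$ and $r\ge1$, the languages with a $(k,r,2/3,1/3)$ no-signalling proof system are exactly those in $\PSPACE$. By Theorem~\ref{thmMain}(ii), the same holds for two provers and polynomially many rounds.
\end{Remark}

\begin{Remark}
If $kr=n^{o(1)}$, the last bound in Theorem~\ref{thmMain} is $2^{n^{o(1)}}$. Therefore the polynomial number of provers in \cite{KRR} cannot be lowered to $n^{o(1)}$, even with an inverse-polynomial gap, unless $\EXP\subseteq\mathsf{SPACE}(2^{n^\delta})$ for every $\delta>0$.
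\end{Remark}

\begin{Remark}
For one round, Theorem~\ref{thmMain}(iii) replaces the ratio $c/s=2^{\Omega(k^2)}$ required in \cite{HK} by $2(2k)^k$, and replaces the space $\poly(n,2^{k^2})$ by $\poly(n)$. In particular, it applies when $k=O(\log n/\log\log n)$, $c\ge1/\poly(n)$ and $s$ is negligible.
\end{Remark}

\begin{Remark}
Theorem~\ref{thmTwo} does not extend to three provers. In Example~\ref{exAnti}, let $p$ be uniform on the winning answers for the three triples that are asked, and zero on all other triples. Then $U_p(\emptyset)=1$ and $\langle G,p\rangle=1$, so $\omega^*(G)>\omega(G)$. This $p$ has $L_p(\emptyset)=0$, and \eqref{eqFormula} penalizes it accordingly.
\end{Remark}

\section{Proof of the Formula for the No-Signalling Value}\label{secFormula}
Two lemmas prepare the proof of Theorem~\ref{thmFormula}. Let $T$ be a set of provers active at $v$, and let $x_T=(x_i:i\in T)$ be questions for them. We write $f[v;x_T]$ for the sum of $f$ over the $|\cA|^{|T|}$ positions obtained by appending $(x_i,a_i)$ to $v_i$ for each $i\in T$. Applying Definition~\ref{defNS} to one prover at a time gives $f[v;x_T]\le f(v)$ for superharmonic $f$, and $f[v;x_T]\ge f(v)$ for subharmonic $f$. For a set $I$ of provers active at $v$, define
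\[
(\partial f)(v,x_I)\triangleq\sum_{T\subseteq I}(-1)^{|T|}f[v;x_T].
\]
This equals $f(v)$ when $I$ is empty. The first lemma builds a strategy by inclusion--exclusion.

\begin{Lemma}\label{lemAbort}
If $(\partial f)(v,x_I)\ge0$ for all $v$, $I$ and $x_I$, then $\langle G,f\rangle\le\omega(G)f(\emptyset)$.
\end{Lemma}
\begin{IEEEproof}
Add a symbol $\bot$ to the answer alphabet. Call the sequence of one prover \textit{regular} if it contains no $\bot$, \textit{aborted} if it contains $\bot$ and every answer after the first $\bot$ is also $\bot$, and \textit{void} otherwise.

Let $w$ be a position over the enlarged alphabet. If some $w_i$ is void, let $\hat f(w)=0$. Otherwise, let $I$ be the set of aborted provers, let $x_i$ be the question that prover $i\in I$ first answered with $\bot$, and let $v$ be obtained from $w$ by deleting all pairs that contain $\bot$. Then let
\[
\hat f(w)=(\partial f)(v,x_I).
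\]
By hypothesis $\hat f\ge0$, and $\hat f=f$ on positions without $\bot$.

We check that $\hat f$ is harmonic. Fix a move $(i,x_i)$ at $w$, and consider the following three cases.

\textbf{Case 1 (some sequence in $w$ is void):} That sequence stays void, so both sides of \eqref{eqHarmonic} are zero.

\textbf{Case 2 (none is void and $w_i$ is aborted):} The answer $\bot$ leaves the value of $\hat f$ unchanged, and every other answer gives zero.

\textbf{Case 3 (none is void and $w_i$ is regular):} The answers in $\cA$ together contribute
\[
\sum_{T\subseteq I}(-1)^{|T|}f[v;x_{T\cup\{i\}}],
\]
and the answer $\bot$ contributes
\[
\sum_{T\subseteq I}(-1)^{|T|}\bigl(f[v;x_T]-f[v;x_{T\cup\{i\}}]\bigr).
\]
The total is $\hat f(w)$.

Now fix $a_0\in\cA$. For a position $v$ over $\cA$, let $Q(v)$ be the sum of $\hat f(w)$ over all $w$ that become $v$ when each $\bot$ is replaced by $a_0$. Merging two answer symbols preserves \eqref{eqHarmonic}. Thus $Q$ is nonnegative and harmonic, with $Q\ge f$ and $Q(\emptyset)=f(\emptyset)$. If $f(\emptyset)=0$, then $Q$ vanishes. Otherwise $Q/f(\emptyset)$ is a no-signalling strategy. In both cases, $\langle G,f\rangle\le\langle G,Q\rangle\le\omega(G)f(\emptyset)$.
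\end{IEEEproof}

The second lemma shows that damping a superharmonic function makes it satisfy the hypothesis of Lemma~\ref{lemAbort} with room to spare.

\begin{Lemma}\label{lemDamp}
Let $E$ be nonnegative and superharmonic. Let $\lambda=1/(2k)$ and $\tilde E(v)=\lambda^{|v|}E(v)$. Then, for all $v$, $I$ and $x_I$,
\[
(\partial\tilde E)(v,x_I)\ge\tfrac13\lambda^DE(v).
\]
\end{Lemma}
\begin{IEEEproof}
We have
\begin{align*}
(\partial\tilde E)(v,x_I)
&=\lambda^{|v|}\sum_{T\subseteq I}(-\lambda)^{|T|}E[v;x_T]\\
&\stackrel{\text{(a)}}{\ge}\lambda^{|v|}E(v)\bigl(2-(1+\lambda)^{|I|}\bigr)\\
&\stackrel{\text{(b)}}{\ge}\tfrac13\lambda^DE(v),
\end{align*}
where (a) uses $0\le E[v;x_T]\le E(v)$ for every nonempty $T$, and (b) uses $(1+\lambda)^k\le e^{1/2}<5/3$ and $|v|\le D$.
\end{IEEEproof}

\begin{IEEEproof}[\textbf{Proof of Theorem~\ref{thmFormula}}]
Let $p$ be the restriction to $\Omega$ of an optimal no-signalling strategy $Q$. Then $U_p=L_p=Q$. This proves the first inequality in \eqref{eqSandwich}, and shows that the maximum in \eqref{eqFormula} is at least $\omega(G)+K$.

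Now fix any $p\in\cU$. By Lemma~\ref{lemDamp} with $E=U_p$, Lemma~\ref{lemAbort} applies to the function $\lambda^{|v|}U_p(v)$. It gives $\lambda^D\langle G,p\rangle\le\omega(G)$, which proves the second inequality in \eqref{eqSandwich}.

For the other half of \eqref{eqFormula}, let $E=U_p-L_p$. This function is nonnegative and superharmonic. Define $\tilde E$ as in Lemma~\ref{lemDamp}, and let
\[
f=L_p+K\tilde E.
\]
Then $f\ge0$, and $f=p$ on $\Omega$. For every $v$ and $x_T$,
\begin{equation}
L_p(v)\le L_p[v;x_T]\le U_p[v;x_T]\le U_p(v).\label{eqSqueeze}
\end{equation}
Consequently, for nonempty $I$,
\begin{align*}
(\partial f)(v,x_I)
&\stackrel{\text{(a)}}{=}\sum_{T\subseteq I}(-1)^{|T|}\bigl(L_p[v;x_T]-L_p(v)\bigr)+K(\partial\tilde E)(v,x_I)\\
&\stackrel{\text{(b)}}{\ge}-2^kE(v)+\tfrac13K\lambda^DE(v)\\
&=0,
\end{align*}
where
\begin{enumerate}
\item[(a)] holds because the signs $(-1)^{|T|}$ sum to zero.
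\item[(b)] follows from \eqref{eqSqueeze} and Lemma~\ref{lemDamp}.
\end{enumerate}
Lemma~\ref{lemAbort} therefore applies to $f$. Since $L_p(\emptyset)\le U_p(\emptyset)\le1$ and $\omega(G)\le1$, it yields
\begin{align*}
\langle G,p\rangle&\le\omega(G)\bigl(L_p(\emptyset)+K(U_p(\emptyset)-L_p(\emptyset))\bigr)\\
&\le\omega(G)+K(1-L_p(\emptyset)).
\end{align*}
Rearranging completes the proof of \eqref{eqFormula}.
\end{IEEEproof}

\section{Two Provers with Many Rounds}\label{secTwo}
For two provers and one round, a table whose marginals are too small can be completed by adding the normalized product of the two deficits \cite{Ito,LW}. We apply this step repeatedly.

\begin{IEEEproof}[\textbf{Proof of Theorem~\ref{thmTwo}}]
Fix $p\in\cU$ and write $U=U_p$. By \eqref{eqSandwich}, it suffices to construct a no-signalling strategy $Q\ge U$. Let $Q(\emptyset)=1$. Suppose that $Q\ge U$ has been defined on the positions with at most $d$ pairs, and that \eqref{eqHarmonic} holds among them. We define $Q$ on the positions with $d+1$ pairs. Below, $uxa$ denotes the sequence $u$ followed by $(x,a)$.

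\textbf{Case 1 (one sequence is empty):} By symmetry, consider the positions $(uxa,\emptyset)$ with $u$ and $x$ fixed. The number $Q(u,\emptyset)-\sum_aU(uxa,\emptyset)$ is nonnegative, since $U$ is superharmonic and $Q(u,\emptyset)\ge U(u,\emptyset)$. Divide it equally among the answers $a$, and add each share to $U(uxa,\emptyset)$ to obtain $Q(uxa,\emptyset)$.

\textbf{Case 2 (neither sequence is empty):} Consider the positions $(uxa,u'x'a')$ with $u,x,u',x'$ fixed. Let
\begin{align*}
\phi(a)&=Q(uxa,u')-\sum_{a'}U(uxa,u'x'a'),\\
\psi(a')&=Q(u,u'x'a')-\sum_{a}U(uxa,u'x'a').
\end{align*}
Both functions are nonnegative, for the same reason as in Case~1. By the induction hypothesis, both sum to
\[
\sigma=Q(u,u')-\sum_{a,a'}U(uxa,u'x'a').
\]
Define
\[
Q(uxa,u'x'a')=U(uxa,u'x'a')+\phi(a)\psi(a')/\sigma,
\]
omitting the last term if $\sigma=0$. The sum over $a'$ is $Q(uxa,u')$, and the sum over $a$ is $Q(u,u'x'a')$.

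The two cases define each new value exactly once. They also establish \eqref{eqHarmonic} for every move at a position with $d$ pairs, which completes the induction.
\end{IEEEproof}

\section{Optimization by Ordered Factorization}\label{secAlgorithm}
We first describe $\cU$ by strategies that may depend on the order in which the provers are questioned.

\begin{Definition}
A \textit{sequential strategy} is a nonnegative function $m$ on histories that equals $1$ on the empty history and satisfies $\sum_am(h,e,a)=m(h)$ for every $h$ and every move $e$ at $v(h)$. The convex set of sequential strategies is denoted by $\cM$. For $m\in\cM$ and $v\in\Omega$, let
\[
p_m(v)\triangleq\min_{h:\,v(h)=v}m(h).
\]
\end{Definition}

\begin{Lemma}\label{lemSequential}
A vector $p\in\mathbb{R}_+^\Omega$ lies in $\cU$ if and only if $p\le p_m$ for some $m\in\cM$.
\end{Lemma}
\begin{IEEEproof}
If $p\le p_m$, backward induction in \eqref{eqU} gives $U_p(v(h))\le m(h)$ for every history $h$, so $p\in\cU$. Conversely, let $p\in\cU$. Define $m$ forwards by dividing $m(h)$ among the histories $(h,e,a)$, $a\in\cA$, in proportion to $U_p(v(h)+(e,a))$, or equally if these numbers all vanish. Since $U_p$ is superharmonic and $U_p(\emptyset)\le1$, induction gives $m(h)\ge U_p(v(h))$ for every $h$. Hence $p\le p_m$.
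\end{IEEEproof}

With this description, both of our objectives become expressions built from sums and minima.

\begin{Definition}
A \textit{formula of depth $\ell$} is a rooted tree with layers $J_0,\ldots,J_\ell$, where $J_\ell$ consists of the root. Each leaf $j\in J_0$ carries a coefficient $c_j>0$ and a complete history $h_j$, and has the value $F_j(m)=c_jm(h_j)$. For $d\ge1$, each $u\in J_d$ has a nonempty set of children $C(u)\subseteq J_{d-1}$. Each such layer is either a \textit{sum layer}, in which $F_u=\sum_{j\in C(u)}F_j$, or a \textit{minimum layer}, in which $F_u=\min_{j\in C(u)}F_j$. The value of the root is denoted by $F(m)$.

The formula has \textit{size parameter} $\beta\ge b$ if $|J_0|\le2^\beta$, the coefficients are $O(\beta)$-bit rationals in $[2^{-\beta},2^\beta]$, and the tree and its labels can be generated in space $\poly(\beta,\ell)$.
\end{Definition}

\begin{Proposition}\label{propFormula}
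Let $\ell\ge1$ and $0<\gamma<1$. For a formula of depth $\ell$ and size parameter $\beta$, a number $P$ with
\[
P\le\max_{m\in\cM}F(m)\le e^{\gamma}P
\]
can be computed in space $(\beta\ell/\gamma)^{O(\ell)}$.
\end{Proposition}

The proof needs two tools. The first is the ordered factorization of a distribution into its input kernels and its channel kernels (cf.\ \cite[Theorem~1]{FY}).

\begin{Lemma}\label{lemFactor}
For every probability distribution $\mu$ on complete histories, there is an $m\in\cM$ such that $m(h)\ge\mu(h)$ for every complete $h$, and
\begin{equation}
\sum_{h:\,\mu(h)>0}m'(h)\frac{\mu(h)}{m(h)}\le1\qquad\text{for all }m'\in\cM.\label{eqFactor}
\end{equation}
\end{Lemma}
\begin{IEEEproof}
For a history $h=(e_1,a_1,\ldots,e_t,a_t)$, let
\begin{align*}
m(h)&=\prod_{i=1}^t\mu(a_i\,|\,e_1,a_1,\ldots,e_{i-1},a_{i-1},e_i),\\
w(h)&=\prod_{i=1}^t\mu(e_i\,|\,e_1,a_1,\ldots,e_{i-1},a_{i-1}).
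\end{align*}
A distribution conditioned on a null event is taken to be uniform on the answers or on the available moves. Then $m\in\cM$, and the chain rule gives $\mu(h)=m(h)w(h)\le m(h)$ for complete $h$. The kernels in $w$ define a randomized schedule. Running it against $m'\in\cM$ produces the complete history $h$ with probability $m'(h)w(h)$. These probabilities sum to $1$, which proves \eqref{eqFactor}.
\end{IEEEproof}

The second tool is the regret bound for exponential weights \cite[Theorem~2.2]{CBL}, rescaled to losses in $[-B,B]$.

\begin{Proposition}\label{propHedge}
Let $C$ be a finite set, let $\eta>0$, and let $g^1,\ldots,g^T\in[-B,B]^C$ be any sequence. Let $\rho^t$ be the distribution on $C$ with $\rho^t_j$ proportional to $\exp(-\eta\sum_{t'<t}g^{t'}_j)$. Then
\[
\frac1T\sum_{t=1}^T\langle\rho^t,g^t\rangle\le\min_{j\in C}\frac1T\sum_{t=1}^Tg^t_j+\frac{\ln|C|}{\eta T}+\frac{\eta B^2}{2}.
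\]
\end{Proposition}

\begin{IEEEproof}[\textbf{Proof of Proposition~\ref{propFormula}}]
For $0\le d\le\ell$, let
\[
\cP_d\triangleq\{p\in\mathbb{R}_+^{J_d}:\text{there is an }m\in\cM\text{ with }p_j\le F_j(m)\text{ for all }j\in J_d\}.
\]
Every $F_j$ is concave, so $\cP_d$ is convex, and so is $\cP_d^\circ$. Let $\theta$ be the largest power of $2$ not exceeding $\gamma/(4\ell+4)$, and set
\[
B_d=(d+2)(\beta+1)+\log_2(1/\theta),\qquad B=B_\ell,\qquad\eta=\frac{\theta}{B^2},\qquad T=\left\lceil\frac{2B^3}{\theta^2}\right\rceil.
\]
When $|C|\le2^\beta$, the last two terms in Proposition~\ref{propHedge} then sum to at most $\theta$.

By induction on $d$, we construct a routine $R_d$. Given a probability vector $\nu$ on $J_d$, it returns $p\in\cP_d$ and $z\in\cP_d^\circ$, with all entries in $[e^{-B_d},e^{B_d}]$, such that
\begin{equation}
\Delta(\nu;p,z)\le4(d+1)\theta.\label{eqGoal}
\end{equation}
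We describe each routine in exact arithmetic. The appendix shows that rounding its input and output preserves membership in $\cP_d$ and $\cP_d^\circ$, lowers each entry by a factor of at most $e^{\theta/2}$, and raises $\Delta$ by at most $2\theta$. It therefore suffices to prove \eqref{eqGoal} with $2\theta$ to spare.

\textbf{Case $d=0$:} Let $\tilde\nu_j=(1-\theta)\nu_j+\theta/|J_0|$ and $\mu(h)=\sum_{j:h_j=h}\tilde\nu_j$. Take $m$ from Lemma~\ref{lemFactor}, and return
\[
p_j=c_jm(h_j),\qquad z_j=\tilde\nu_j/p_j.
\]
Clearly $p\in\cP_0$. For $m'\in\cM$, the sum $\sum_jc_jm'(h_j)z_j$ equals the left side of \eqref{eqFactor}, so $z\in\cP_0^\circ$. Since $\theta2^{-\beta}\le\tilde\nu_j\le m(h_j)\le1$, all entries lie in $[\theta2^{-2\beta},2^\beta]$, and they remain in the required range after rounding. Finally,
\[
\Delta(\nu;p,z)=\sum_j\nu_j\ln\frac{\nu_j}{\tilde\nu_j}\le\ln\frac1{1-\theta}\le2\theta.
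\]

\textbf{Case $d\ge1$, sum layer:} For $t=1,\ldots,T$, do the following. For each $u\in J_d$, let $\rho^t(\cdot|u)$ be the distribution on $C(u)$ with
\begin{equation}
\rho^t(j|u)\propto\exp\Bigl(-\eta\sum_{t'<t}\ln z^{t'}_j\Bigr).\label{eqUpdate}
\end{equation}
Let $\nu^t_j=\nu_u\rho^t(j|u)$ for $j\in C(u)$, and let $(p^t,z^t)$ be the output of $R_{d-1}$ on $\nu^t$. At the end, form the averages $\bar p=\frac1T\sum_tp^t$ and $\bar z=\frac1T\sum_tz^t$, and return
\begin{equation}
p_u=\sum_{j\in C(u)}\bar p_j,\qquad z_u=\min_{j\in C(u)}\bar z_j.\label{eqReturn}
\end{equation}

By convexity, $\bar p\in\cP_{d-1}$ and $\bar z\in\cP_{d-1}^\circ$. Hence $p\in\cP_d$. Also $z\in\cP_d^\circ$, because every $m\in\cM$ satisfies
\begin{equation}
\sum_{u\in J_d}F_u(m)z_u\le\sum_{j\in J_{d-1}}F_j(m)\bar z_j\le1.\label{eqDual}
\end{equation}
The entries lie in $[e^{-B_{d-1}},2^\beta e^{B_{d-1}}]$, and so remain in the required range after rounding. To bound $\Delta$, consider
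\begin{align*}
4d\theta
&\stackrel{\text{(a)}}{\ge}\frac1T\sum_t\sum_j\nu^t_j\ln\frac{\nu^t_j}{p^t_j}-\sum_u\nu_u\,\frac1T\sum_t\sum_{j\in C(u)}\rho^t(j|u)\ln z^t_j\\
&\stackrel{\text{(b)}}{\ge}\frac1T\sum_t\sum_u\nu_u\ln\frac{\nu_u}{\sum_{j\in C(u)}p^t_j}-\sum_u\nu_u\min_{j\in C(u)}\frac1T\sum_t\ln z^t_j-\theta\\
&\stackrel{\text{(c)}}{\ge}\sum_u\nu_u\ln\frac{\nu_u}{p_u}-\sum_u\nu_u\ln z_u-\theta\\
&=\Delta(\nu;p,z)-\theta,
\end{align*}
where
\begin{enumerate}
\item[(a)] is \eqref{eqGoal} for $R_{d-1}$, averaged over $t$.
\item[(b)] applies the log-sum inequality to the first term, and Proposition~\ref{propHedge} with $g^t_j=\ln z^t_j$ to the second, within each $C(u)$.
\item[(c)] follows from \eqref{eqReturn} and the concavity of the logarithm.
\end{enumerate}
Thus \eqref{eqGoal} holds with $3\theta$ to spare.

\textbf{Case $d\ge1$, minimum layer:} Exchange the roles of $p$ and $z$. That is, use $\ln p^{t'}_j$ in place of $\ln z^{t'}_j$ in \eqref{eqUpdate}, and return
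\[
p_u=\min_{j\in C(u)}\bar p_j,\qquad z_u=\sum_{j\in C(u)}\bar z_j.
\]
Again $p\in\cP_d$. Inequality \eqref{eqDual} still holds, since $F_u\le F_j$ for $j\in C(u)$. The range of the entries is the same. The bound on $\Delta$ is also the same, because $\Delta(\nu;p,z)$ is symmetric in $p$ and $z$.

This completes the induction. The top layer has one element, so $R_\ell$ on the input $\nu=1$ returns two numbers $p$ and $z$. Their membership in $\cP_\ell$ and $\cP_\ell^\circ$ means that $p\le\max_mF(m)\le1/z$, and \eqref{eqGoal} gives $1/z\le e^\gamma p$. We take $P=p$. The space used is bounded in the appendix.
\end{IEEEproof}

\section{Proof of the Space Bounds}\label{secSpace}
\begin{IEEEproof}[\textbf{Proof of Theorem~\ref{thmSpace}}]
Both values are zero if $G$ vanishes, so assume that it does not. By Definition~\ref{defGame}, there are at most $2^b$ complete histories, $D\le b$, and $K\le2^{2b+2}$.

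We begin with (ii). By Lemma~\ref{lemSequential}, $\omega^*(G)$ is the maximum over $\cM$ of
\begin{equation}
\langle G,p_m\rangle=\sum_{v:\,G(v)>0}\ \min_{h:\,v(h)=v}G(v)m(h).\label{eqDepthTwo}
\end{equation}
This is a formula of depth $2$ with size parameter $O(b)$, whatever the values of $k$ and $r$. Proposition~\ref{propFormula} with $\gamma=\epsilon/2$ proves (ii).

For (i), the objective in \eqref{eqFormula} is nondecreasing in $p$. Theorem~\ref{thmFormula} and Lemma~\ref{lemSequential} therefore give
\[
\omega(G)+K=\max_{m\in\cM}\bigl\{\langle G,p_m\rangle+KL_{p_m}(\emptyset)\bigr\}.
\]
Unfold the recursion \eqref{eqL} along the tree of histories. This expresses $KL_{p_m}(\emptyset)$ through $2D$ alternating layers of sums and minima, applied to the quantities
\[
Kp_m(v(h'))=\min_{h:\,v(h)=v(h')}Km(h),
\]
one for each complete history $h'$. The result is a formula of depth $2D+1$ with at most $2^{2b}$ leaves. Its first layer is a minimum layer and its second is a sum layer, as in \eqref{eqDepthTwo}.

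Extend \eqref{eqDepthTwo} to depth $2D+1$ by nodes with one child, and join the two formulas by a final sum. We obtain a formula of depth $2D+2$ with size parameter $O(b)$. Apply Proposition~\ref{propFormula} with $\gamma=\epsilon/(K+1)$. The output $P$ satisfies
\[
0\le\omega(G)+K-P\le(K+1)(1-e^{-\gamma})\le\epsilon,
\]
so $P-K$ is the required estimate. The space used is $(bK/\epsilon)^{O(D)}=(bk^D/\epsilon)^{O(D)}$.
\end{IEEEproof}

\begin{IEEEproof}[\textbf{Proof of Theorem~\ref{thmMain}}]
A polynomial-time verifier uses polynomially many coins and exchanges messages of polynomial length. Its game thus has size parameter $b=\poly(n)$. Each $G(v)$ can be computed in polynomial space by enumerating the coins, which supplies the oracle in Theorem~\ref{thmSpace}.

If $c-s\ge1/\poly(n)$, then Theorem~\ref{thmSpace}(i) with $\epsilon=(c-s)/3$ decides the language in space $(nk^{kr})^{O(kr)}$. This proves case (i) and the last statement of the theorem.

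In case (ii), Theorem~\ref{thmTwo} gives $\omega(G)=\omega^*(G)$. Theorem~\ref{thmSpace}(ii), with a sufficiently small inverse-polynomial $\epsilon$, distinguishes $\omega^*(G)\ge c$ from $\omega^*(G)\le s$ in polynomial space.

In case (iii), it follows from \eqref{eqSandwich} that $\omega^*(G)\ge c$ on inputs in the language, and that $\omega^*(G)\le(2k)^{kr}s\le c/2$ on all other inputs. Theorem~\ref{thmSpace}(ii) with $\epsilon=1/4$ distinguishes the two.
\end{IEEEproof}

\section{Conclusion}\label{secConclusion}
We have expressed the no-signalling value of a game through the largest and the smallest mass that a table receives under a zero-delay schedule. The resulting optimization problem has depth $2kr+2$, regardless of the alphabets, and the ordered factorization solves it one layer at a time. Consequently, no-signalling proofs with any constant number $k\ge2$ of provers and any constant number of rounds recognize exactly $\PSPACE$. The same holds for two provers and polynomially many rounds.

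Two cases are not settled here. For a slowly growing number of provers with constant error, our space bound is superpolynomial, and we do not know whether this is necessary. For three provers with polynomially many rounds and constant error, our bounds do not improve on $\EXP$.

\appendix[Precision and Space in Proposition~\ref{propFormula}]
\textit{Rounding the input.} Let $\xi=(\theta/4B)^2$. When $R_d$ is called on $\nu$, it is actually given nonnegative integers $w_j$ such that $\hat\nu_j=w_j/\sum_iw_i$ satisfies $\|\hat\nu-\nu\|_1\le\xi$, and it runs on $\hat\nu$. Since $|J_d|\le2^\beta$, integers of $O(B)$ bits suffice.

Two distributions on $J_d$ at $\ell_1$-distance at most $\xi\le1/e$ have entropies that differ by at most $\xi\ln(|J_d|/\xi)$ \cite[Theorem~17.3.3]{CT}. Moreover, the outputs satisfy $|\ln(p_jz_j)|\le2B$. Hence
\[
|\Delta(\nu;p,z)-\Delta(\hat\nu;p,z)|\le2B\xi+\xi\ln\frac{|J_d|}{\xi}\le3B\xi+\sqrt\xi\le\theta.
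\]
The exact distributions in \eqref{eqUpdate} are thus needed only in the analysis.

\textit{Rounding the output.} Before rounding, the entries of $p$ and $z$ are rational and are computed exactly. Each is then rounded down to a multiple of $2^{-B'}$, where $B'=O(B)$ is large enough that the entry decreases by a factor of at most $e^{\theta/2}$. Decreasing entries preserves membership in $\cP_d$ and in $\cP_d^\circ$, and this step raises $\Delta$ by at most $\theta$. The two roundings together cost at most $2\theta$.

\textit{Space.} A run of $R_d$ is a fixed sequence of steps. Each step produces one table, which is either the integer input of a call or the rounded output of a call. The number $S_d$ of steps satisfies $S_0=1$ and $S_d\le T(S_{d-1}+1)+1$. Therefore $S_\ell\le(3T)^\ell$.

Given access to the earlier tables, any entry of a table can be computed in space $\poly(B/\theta)$, as follows.
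\begin{enumerate}
\item An output entry of $R_0$ requires $O(D)$ sums over $J_0$, and $O(D)$ products and quotients of these sums.
\item Any other output entry requires averages of $T$ numbers, followed by a sum or a minimum over $C(u)$.
\item An input entry requires evaluating \eqref{eqUpdate} to $O(B)$ bits, where the exponents have magnitude at most $\eta TB=\poly(B/\theta)$.
\end{enumerate}

The tables are never stored. Whenever an entry of an earlier table is needed, it is recomputed recursively. The recursion has depth at most $S_\ell$, and each level uses space $\poly(B/\theta)$. The total is
\[
(3T)^\ell\,\poly(B/\theta)=(\beta\ell/\gamma)^{O(\ell)},
\]
as claimed.

\end{document}
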